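\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\bR{\mathbf{R}}
\def\cE{\mathcal{E}}
\def\m{\mathfrak{m}}
\def\zm{z_{\min}}
\def\Zt{Z_{\rm tot}}
\def\oP{\overline{\Phi}}
\def\eps{\varepsilon}

\begin{document}
\title{Uniform separation of the nuclei in large molecules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ electrons and $M$ classical nuclei in $\R^3$, described by the many-body Schr\"odinger operator with Coulomb forces. We prove that when the nuclei minimize the energy, the distance between any two of them is bounded below by a constant that depends only on the largest nuclear charge, and not on $N$ or $M$. The same holds for all configurations within a bounded energy of the minimum. The proof rests on an exponential bound for the fluctuating electrostatic potential.
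\end{abstract}

\maketitle

\section{Introduction}

Neighbouring atoms in matter sit a few Bohr radii apart, whether the sample contains two of them or $10^{23}$. This is attributed to the Pauli principle. Dyson and Lenard \cite{DL} proved in 1967 that the energy of electrons and nuclei is bounded below linearly in the number of particles, and Lieb and Thirring \cite{LT75} found a short proof in 1975. It follows that the volume grows at least linearly \cite{Lieb76}. These theorems concern the system as a whole. They allow some of the nuclei of a large molecule to be arbitrarily close to each other.

Excluding this is a first step in the problem of explaining crystals from the Schr\"odinger equation \cite[Problem 13]{Simon}. For classical pair potentials of Lennard-Jones type, a lower bound on the distances that is uniform in the number of atoms is known; see \cite{Blanc} and the review \cite{BL15}. In Schr\"odinger theory, the results on solids prescribe the nuclear positions or assume control of their distances \cite{Fef,HLS,BL12}. When the positions are optimized, the energy per volume converges \cite{HLS}, but this says nothing about an individual pair. We refer to \cite{Lew25} for open questions on these systems, and to \cite{OAI} for the recent uniform bound on the number of electrons that given nuclei can bind. In this paper we prove the uniform separation of the nuclei in the full many-body theory.

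\subsection{Main results}
We consider $M\ge2$ nuclei with charges $z_1,\dots,z_M\ge1$ at distinct positions $\bR=(R_1,\dots,R_M)$, and write
\[
\zm=\min_j z_j,\qquad Z=\max_j z_j,\qquad \Zt=\sum_j z_j,\qquad \m=\sum_j z_j\delta_{R_j}.
\]
The Hamiltonian of $N$ electrons is
\begin{equation}\label{eq:H}
H_N(\bR)=\sum_{i=1}^N\Big(-\Delta_{i}-\sum_{j=1}^M\frac{z_j}{|x_i-R_j|}\Big)+\sum_{i<k}\frac1{|x_i-x_k|}+\sum_{j<k}\frac{z_jz_k}{|R_j-R_k|}
\end{equation}
on the antisymmetric space $\bigwedge^N L^2(\R^3;\mathbb C^2)$. The Born--Oppenheimer energy and its infimum are
\[
E_N(\bR)=\inf\sigma(H_N(\bR)),\qquad E_N=\inf_{\bR}E_N(\bR).
\]
We call $\bR$ a \emph{minimizer} if $E_N(\bR)=E_N$. Minimizers exist for all neutral molecules with integer charges \cite{LT86}.

Two kinds of lower bounds on $d_j=\min_{k\ne j}|R_j-R_k|$ are known for minimizers. For neutral molecules with equal charges, the electrostatic inequality of Lieb and Yau \cite{LY} and the Lieb--Thirring inequality give
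\begin{equation}\label{eq:average}
\frac1M\sum_{j=1}^M\frac1{d_j}\le C_Z
\end{equation}
(see \cite[Chapters 5 and 7]{LS}). For the closest pair this yields only $d_j\ge 1/(C_ZM)$. For fixed $M$ and large comparable charges, Solovej \cite{Sol90} and Ruskai and Solovej \cite{RS} proved that $d_j\gg Z^{-1/3}$, and Ivrii \cite{Ivrii} reached $Z^{-5/21}$. These proofs use asymptotics of the total energy, so their constants depend on $M$. To our knowledge, no bound on $\min_j d_j$ independent of $M$ was available, even for hydrogen.

Throughout, $c$ and $C$ are positive universal constants. Our main result is the following.

\begin{theorem}[Separation of the nuclei]\label{thm:main}
For all $N$, $M$ and $z_1,\dots,z_M\ge1$, every minimizer satisfies
\begin{equation}\label{eq:main}
|R_j-R_k|\ \ge\ c\,\frac{\max\{z_j,z_k\}}{Z^{4/3}}\qquad\text{for all } j\neq k .
\end{equation}
Moreover, every ball of radius $r\ge Z^{-1/3}$ contains a nuclear charge of at most $CZ^2r^3$.
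\end{theorem}

\begin{remark}[Dependence on the charges]
For equal charges, \eqref{eq:main} reads $d_j\ge cZ^{-1/3}$. For fixed $M$ and $Z\to\infty$, the results of \cite{Sol90,RS,Ivrii} are stronger. One expects a lower bound independent of both $M$ and $Z$, which we do not prove.
\end{remark}

\begin{remark}[Infinite systems and statistics]
By \eqref{eq:main}, any sequence of translated minimizers with bounded $Z$ and $M\to\infty$ has a locally convergent subsequence, and the limit is a uniformly discrete set. The Pauli principle is necessary here. For neutral systems with bosonic electrons and fixed $Z$, the minimal energy is of order $-M^{5/3}$ \cite{Lieb79}, whereas uniformly separated nuclei give an energy of at least $-C_ZM$.
\end{remark}

The proof also controls the energy needed to extract a nucleus and the positive charge that a molecule can carry. Let $\bR\setminus R_j$ be the configuration with the $j$-th nucleus deleted. Let $\operatorname{cap}$ be the Newtonian capacity, normalized so that a ball of radius $r$ has capacity $r$.

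\begin{corollary}[Binding energy and charge]\label{cor}
Every minimizer satisfies
\begin{equation}\label{eq:charge}
\Zt-N\le CZ^{4/3}\operatorname{cap}\Big(\bigcup_j\overline{B_{Z^{-1/3}}(R_j)}\Big).
\end{equation}
If $N\le\Zt$, then for every $j$
\begin{equation}\label{eq:binding}
0\le E_N(\bR\setminus R_j)-E_N(\bR)\le Cz_jZ^{4/3}.
\end{equation}
\end{corollary}

Finally, the separation extends to configurations that are not minimizers. The Born--Oppenheimer energy has a repulsive core, uniformly in the size of the molecule.

\begin{theorem}[Repulsive core of the energy surface]\label{thm:core}
For every $0<\eta<1$ there is a constant $C_\eta$, depending only on $\eta$, such that for all $N$, $M$, all charges $z_1,\dots,z_M\ge1$, all $\bR$ and all $j\ne k$,
\begin{equation}\label{eq:core}
\frac{z_jz_k}{|R_j-R_k|}\le\Big(1+\eta\frac{z_j}{\zm}\Big)\big(E_N(\bR)-E_N\big)+C_\eta z_jZ^{4/3}.
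\end{equation}
\end{theorem}

\begin{remark}[Sharpness]
For equal charges, \eqref{eq:core} gives
\[
E_N(\bR)\ge E_N+\frac{1}{1+\eta}\,\frac{Z^2}{\min_jd_j}-C_\eta Z^{7/3}.
\]
The factor $(1+\eta)^{-1}$ cannot be replaced by a number larger than $1$, since the electronic energy stays bounded when two nuclei merge. The theorem needs neither a minimizer nor an electronic ground state to exist.
\end{remark}

\subsection{Ideas of the proof}
We first give a heuristic argument that ignores fluctuations, and then explain how the fluctuations are controlled.

Take a length $\ell$ as the new unit, and multiply the energy by $\ell$. The Hamiltonian becomes the operator $H$ obtained from \eqref{eq:H} by replacing $-\Delta_i$ with $-h\Delta_i$, where $h=1/\ell$. Let $E_*$ be its lowest energy over all states and nuclear positions. Let $\Lambda$ be a number such that, in the new units,
\begin{equation}\label{eq:Lambda}
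\m\big(\overline{B_1(x)}\big)\le\Lambda\quad\text{for all }x\in\R^3,\qquad\text{and put}\quad \alpha=\Lambda^{1/3}/h .
\end{equation}
We will choose $\ell$ so that $\alpha$ is a small constant.

Fix a smooth radial probability density $f$ that is positive in $B_1(0)$ and zero outside. Put $v=f*|\cdot|^{-1}$ and $w=|\cdot|^{-1}-v$. The smoothed electrostatic potential is the multiplication operator
\begin{equation}\label{eq:Phi}
\Phi(x)=\sum_{j=1}^Mz_j\,v(x-R_j)-\sum_{i=1}^Nv(x-x_i).
\end{equation}

\bigskip\noindent
{\em Without fluctuations:} Take the smallest admissible $\Lambda$, and pretend that $\Phi$ and the electron density $\rho$ are deterministic. In a minimizer, no nucleus sits where the potential of the other particles is positive, since it could be sent to infinity. This suggests $\Phi\lesssim\Lambda$ near the nuclei. Elsewhere $\Phi$ is subharmonic, so $\Phi\lesssim \Lambda$ everywhere.

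Electrons can be sent to infinity too, so their Fermi energy satisfies $h\rho^{2/3}\lesssim\Lambda$. That is, $\rho\lesssim\alpha^{3/2}\Lambda$. Finally, by Newton's theorem a nucleus gains energy by moving, unless its nuclear neighbours are outweighed by the nearby electrons. Hence $\Lambda\lesssim Z+\alpha^{3/2}\Lambda$, which gives $\Lambda\lesssim Z$ and $\ell\gtrsim Z^{-1/3}$.

\bigskip\noindent
{\em Many-body theory:} The potential that acts on an electron is correlated with its position, so a bound on the mean of $\Phi$ is not enough. We need the upper tail of a sum of $N$ long-range terms, uniformly in $N$.

\begin{proposition}\label{prop}
There is a universal constant $0<\alpha_0\le1$ with the following property. Assume \eqref{eq:Lambda} with $\alpha\le\alpha_0$. Let $\Psi$ be a normalized eigenfunction of $H$ with eigenvalue $E_*+\cE$, where $\cE\le\zm\Lambda$. Then for all $x\in\R^3$ and $\lambda>0$,
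\begin{equation}\label{eq:exp}
\langle\Psi,e^{\lambda\Phi(x)}\Psi\rangle\le\exp\big[C(1+\Lambda\lambda+h\Lambda\lambda^3)\big].
\end{equation}
Furthermore, the density of $\Psi$ satisfies
\begin{equation}\label{eq:density}
\|\rho_\Psi\|_{L^{5/3}(B_1(x))}\le C(1+\alpha^{1/5}\Lambda).
\end{equation}
\end{proposition}

We obtain \eqref{eq:exp} by the method that Nam and Rademacher \cite{NR} used for the number $\mathcal N_+$ of excitations in a Bose gas, which is a relative of Agmon's method \cite{Agmon}. They test a lower bound $H-E\ge c\,\mathcal N_+-C$ on the tilted eigenfunction $e^{\kappa\mathcal N_+}\Psi$, whose excess energy is a double commutator. Here the tilt is $e^{\lambda\Phi(x_0)/2}$, and the lower bound comes from removing a nucleus:
\begin{equation}\label{eq:coercive}
H-E_*\ \ge\ z_j\Big(\sum_{k\ne j}\frac{z_k}{|R_j-R_k|}-\sum_{i=1}^N\frac1{|R_j-x_i|}\Big).
\end{equation}

There are two new difficulties. The bound \eqref{eq:coercive} is available only at the nuclei, and the double commutator involves all the electrons. Both are resolved by tilting at the point $x_0$ where the exponential moment is largest. This point can be taken next to a nucleus. The mean potential of the tilted state is also largest at $x_0$, and this limits the number of electrons around $x_0$ at every distance.

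Removing an extremal particle is the classical argument for Lennard-Jones clusters \cite{Blanc}. Averaging over the position of one charge was used for the classical Coulomb gas by Thoma \cite{Tho24}, following an unpublished argument of Lieb. A maximum principle for correlation functions of that gas appears in \cite{Tho25}.

\medskip\noindent
{\bf Structure of the paper.} Section \ref{sec:prel} contains the inequalities obtained by moving or removing particles. Proposition \ref{prop} is proved in Section \ref{sec:prop}, and the main results in Section \ref{sec:main}.

\section{Preliminaries}\label{sec:prel}

In Sections \ref{sec:prel} and \ref{sec:prop} we work with $H$ and assume \eqref{eq:Lambda} with $\alpha\le1$. In particular $1\le z_j\le\Lambda$. We allow $N=0$, in which case the Hilbert space is $\mathbb C$.

We use the IMS localization formula and two further standard facts \cite{CFKS,LS}.
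\begin{itemize}
\item The energy $E_N(\bR)$ is nonincreasing in $N$, and it is an eigenvalue if $E_N(\bR)<E_{N-1}(\bR)$ (the HVZ theorem).
\item Every operator $0\le\gamma\le1$ on $L^2(\R^3;\mathbb C^2)$ with density $\rho_\gamma$ satisfies $\operatorname{Tr}(-\Delta\gamma)\ge c\int\rho_\gamma^{5/3}$ (the Lieb--Thirring inequality \cite{LT75}).
\end{itemize}

By a \emph{state} we mean a normalized antisymmetric function $\xi\in H^1$. We write $\E_\xi$ for the expectation in $\xi$ and $\rho_\xi$ for its density, and define
\begin{gather*}
\delta_\xi=\langle\xi,H\xi\rangle-E_*,\qquad \oP_\xi=\E_\xi\Phi=v*(\m-\rho_\xi),\\
\varrho_\xi=\sup_x\|\rho_\xi\|_{L^{5/3}(B_1(x))},\qquad P_\xi=\sup_x\big(\E_\xi[\Phi(x)_+^2]\big)^{1/2}.
\end{gather*}
All of these are finite, and $\delta_\xi\ge0$.

\subsection{Elementary estimates}
By Newton's theorem, $w(x)=\int f(y)(|x|^{-1}-|y|^{-1})_+\,dy$. Hence
\begin{equation}\label{eq:w}
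c\,\mathbf 1_{\{|x|\le1/2\}}\le w(x)\le|x|^{-1}\mathbf 1_{\{|x|\le1\}},\qquad 0\le v\le v(0),\qquad |\nabla v(x)|\le \frac{C}{(1+|x|)^{2}}.
\end{equation}
For every configuration of the electrons,
\begin{equation}\label{eq:subharm}
\Delta\Phi\ge-4\pi f*\m\ge-C\Lambda .
\end{equation}

\begin{lemma}\label{lem:elem}
\begin{itemize}
\item[(i)] If $D$ is smooth and $\Delta D\ge-b$ on $B_r(x)$, with $r\le2$ and $b\ge0$, then $D(x)\le|B_r|^{-1}\int_{B_r(x)}D+Cb$.
\item[(ii)] If $D\ge0$ is smooth and $|\Delta D|\le b$ on $B_2(x)$, then $D(y)\le8D(x)+Cb$ for $|y-x|\le1$.
\item[(iii)] For every state $\xi$ and every $y\in\R^3$,
\[
(w*\rho_\xi)(y)\le C\Big(\int_{B_1(y)}\rho_\xi\Big)^{1/6}\varrho_\xi^{5/6}\le C\varrho_\xi .
\]
\item[(iv)] If a random variable $X$ satisfies $\E e^{\lambda X}\le e^a$ with $a\ge0$ and $\lambda>0$, then $(\E X_+^2)^{1/2}\le(a+2)/\lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
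(i) The function $D+b|\cdot-x|^2/6$ is subharmonic.

(ii) Apply (i) to $D$ on $B_1(y)$. Since $D\ge0$, its mean there is at most $8$ times its mean on $B_2(x)$. Then apply (i) to $-D$ on $B_2(x)$.

(iii) Split the integral at the distance $s>0$ from $y$. H\"older's inequality gives the bound $s^{-1}\int_{B_1(y)}\rho_\xi+Cs^{1/5}\varrho_\xi$. Now optimize over $s$.

(iv) Use $\lambda X_+\le a+(\lambda X-a)_+$ and $t_+^2\le2e^t$.
\end{proof}

\subsection{Moving and removing particles}
The mean potential acting on the $j$-th nucleus is
\[
\varphi_{j}(y)=\sum_{k\ne j}\frac{z_k}{|y-R_k|}-\int\frac{\rho_\xi(x)}{|y-x|}\,dx .
\]

\begin{lemma}[Nuclei]\label{lem:nuc}
For every state $\xi$, every $j$ and every $y\in\R^3$,
\begin{equation}\label{eq:move}
\varphi_j(R_j)\le\varphi_j(y)+\delta_\xi/z_j,\qquad\varphi_j(R_j)\le\delta_\xi/z_j .
\end{equation}
Moreover,
\begin{align}
\oP_\xi(R_j)&\le\varphi_j(R_j)+v(0)z_j+(w*\rho_\xi)(R_j),\label{eq:PhiR}\\
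\sum_{k\ne j}z_k\,w(R_j-R_k)&\le\delta_\xi/z_j+(w*\rho_\xi)(R_j).\label{eq:neighbours}
\end{align}
\end{lemma}

\begin{proof}
Moving $R_j$ to $y$ changes the energy of $\xi$ by $z_j(\varphi_j(y)-\varphi_j(R_j))$, and the new energy is at least $E_*$. This is the first bound in \eqref{eq:move}. Since $\rho_\xi\in L^1\cap L^{5/3}$, we have $\varphi_j(y)\to0$ as $|y|\to\infty$. This gives the second bound, which is \eqref{eq:coercive}.

By the definitions of $v$ and $w$,
\begin{equation}\label{eq:ident}
\begin{aligned}
\oP_\xi&=f*\varphi_j+z_jv(\cdot-R_j),\\
\varphi_j(R_j)-(f*\varphi_j)(R_j)&=\sum_{k\ne j}z_kw(R_j-R_k)-(w*\rho_\xi)(R_j).
\end{aligned}
\end{equation}
As $w\ge0$, this implies \eqref{eq:PhiR}. Averaging the first bound in \eqref{eq:move} against $f(y-R_j)$ gives \eqref{eq:neighbours}.
\end{proof}

\begin{lemma}[Electrons]\label{lem:el}
Every state $\xi$ satisfies
\begin{equation}\label{eq:el}
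\varrho_\xi^{5/3}\le C+\frac Ch\big(\delta_\xi+\Lambda^2+P_\xi^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Fix $y\in\R^3$. Let $\chi$ be the translate of a fixed smooth function such that $0\le\chi\le1$, $\chi=1$ on $B_1(y)$ and $\chi=0$ outside $B_2(y)$. Put $g=t\chi^2$, where the universal constant $0<t\le1/2$ is chosen below. Write $\chi_i=\chi(x_i)$ and $g_i=g(x_i)$.

We remove the $i$-th electron with probability $g_i$, using the usual geometric localization (see \cite{Lew11}). For $S\subset\{1,\dots,N\}$ let
\[
J_S=\prod_{i\in S}g_i^{1/2}\prod_{i\notin S}(1-g_i)^{1/2}.
\]
Then $\sum_SJ_S^2=1$ and $\sum_S|\nabla J_S|^2\le Ct\sum_i\mathbf 1_{B_2(y)}(x_i)$. The IMS formula gives
\[
\langle\xi,H\xi\rangle\ge\sum_S\langle J_S\xi,HJ_S\xi\rangle-Cth\varrho_\xi .
\]

The terms of $H$ that involve no electron in $S$ form the Hamiltonian of $N-|S|$ electrons. The function $J_S\xi$ is antisymmetric in those electrons, so these terms contribute at least $E_*\|J_S\xi\|^2$. The kinetic energies of the electrons in $S$ add up to
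\[
h\sum_S\sum_{i\in S}\|\nabla_i(J_S\xi)\|^2=th\sum_i\|\nabla_i(\chi_i\xi)\|^2\ge cth\int(\chi^2\rho_\xi)^{5/3}.
\]
Here we applied the Lieb--Thirring inequality to $\chi\gamma_\xi\chi$, where $\gamma_\xi$ is the one-body density matrix of $\xi$. The sum of $J_S^2$ over the sets containing $i$ is $g_i$, and over the sets meeting $\{i,k\}$ it is $g_i+g_k-g_ig_k$. Therefore
\begin{equation}\label{eq:IMS}
\delta_\xi\ge cth\int(\chi^2\rho_\xi)^{5/3}-Cth\varrho_\xi+\E_\xi\mathcal W,
\end{equation}
where
\[
\mathcal W=-\sum_{i,j}\frac{g_iz_j}{|x_i-R_j|}+\sum_{i\ne k}\frac{g_i-\frac12g_ig_k}{|x_i-x_k|}.
\]

Put $n=\sum_i\chi_i^2$. Splitting $|\cdot|^{-1}=v+w$ and using \eqref{eq:Phi}, we obtain
\begin{equation}\label{eq:W}
\frac{\mathcal W}t\ge-\sum_i\chi_i^2\big[\Phi(x_i)+v(0)+(w*\m)(x_i)\big]-\frac t2v(0)n^2+\frac12\sum_{i\ne k}\chi_i^2w(x_i-x_k).
\end{equation}
Cover $B_2(y)$ by a bounded number of disjoint cubes $Q$ of side $1/4$, and put $n_Q=\sum_{x_i\in Q}\chi_i^2$. An electron in $Q$ has at least $n_Q-1$ others within distance $1/2$. By \eqref{eq:w} and the Cauchy--Schwarz inequality, the last term in \eqref{eq:W} is at least
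\[
c\sum_Q(n_Q^2-n_Q)\ge c_1n^2-Cn
\]
with a universal $c_1>0$. We fix $t$ such that $tv(0)\le c_1$. Then
\begin{align*}
\frac{\mathcal W}t&\ge\frac{c_1}2n^2-n\Big(C+\sup_{B_2(y)}\Phi_+\Big)-\sum_i\chi_i^2(w*\m)(x_i)\\
&\ge-C-C\sup_{B_2(y)}\Phi_+^2-\sum_i\chi_i^2(w*\m)(x_i).
\end{align*}

By \eqref{eq:subharm} and Lemma \ref{lem:elem}(i), $\sup_{B_2(y)}\Phi_+\le C\int_{B_3(y)}\Phi_++C\Lambda$. Also $\|w*\m\|_{L^{5/2}(B_2(y))}\le C\Lambda$, because $w\in L^{5/2}$ is supported in the unit ball. Hence
\[
\E_\xi\mathcal W\ge-C(P_\xi^2+\Lambda^2+\Lambda\varrho_\xi).
\]
We insert this in \eqref{eq:IMS} and take the supremum over $y$:
\[
h\varrho_\xi^{5/3}\le C\big(\delta_\xi+\Lambda^2+P_\xi^2+h\varrho_\xi+\Lambda\varrho_\xi\big).
\]
By Young's inequality, the last two terms can be absorbed into the left side at the cost $Ch+Ch^{-3/2}\Lambda^{5/2}$. Since $h^{-3/2}\Lambda^{5/2}=\alpha^{3/2}\Lambda^2\le\Lambda^2$, this proves \eqref{eq:el}.
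\end{proof}

\section{Proof of Proposition \ref{prop}}\label{sec:prop}

For $\lambda>0$ define
\[
u_\lambda(x)=\E_\Psi e^{\lambda\Phi(x)},\qquad\psi(\lambda)=\sup_x\log u_\lambda(x).
\]
The function $u_\lambda$ is smooth. By dominated convergence it tends to $1$ at infinity. Thus
\begin{equation}\label{eq:apriori}
0\le\psi(\lambda)\le v(0)\Zt\lambda .
\end{equation}
We will prove that, with $A(\lambda)=1+\Lambda\lambda+h\Lambda\lambda^3$,
\begin{equation}\label{eq:recursion}
\psi(\lambda)\le CA(\lambda)+C\alpha^{1/2}\psi(2\lambda).
\end{equation}
Fix $\lambda$. We may assume that $\psi(\lambda)>0$, so that $u_\lambda$ attains its maximum.

\subsection{The tilted state}
Outside $K=\bigcup_j\overline{B_1(R_j)}$ we have $\Delta\Phi\ge0$ by \eqref{eq:subharm}. Hence $e^{\lambda\Phi}$ and $u_\lambda$ are subharmonic there. By the maximum principle, $u_\lambda$ has a global maximum point $x_0\in K$. Fix $j$ with $|x_0-R_j|\le1$, and define the state
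\[
\xi=u_\lambda(x_0)^{-1/2}\,W\Psi,\qquad W=e^{\lambda\Phi(x_0)/2}.
\]
For every $y\in\R^3$ we have
\[
\E_\xi e^{\lambda(\Phi(y)-\Phi(x_0))}=\frac{u_\lambda(y)}{u_\lambda(x_0)}\le1,\qquad \E_\xi e^{-\lambda\Phi(x_0)}=e^{-\psi(\lambda)}.
\]
Jensen's inequality therefore gives
\begin{equation}\label{eq:max}
\oP_\xi(y)\le\oP_\xi(x_0)\quad\text{for all }y,\qquad\qquad\psi(\lambda)\le\lambda\oP_\xi(x_0).
\end{equation}
The Cauchy--Schwarz inequality and $u_\lambda(x_0)\ge1$ give $\E_\xi e^{\lambda\Phi(y)}\le e^{\psi(2\lambda)}$. So by Lemma \ref{lem:elem}(iv),
\begin{equation}\label{eq:P}
\lambda P_\xi\le\psi(2\lambda)+2 .
\end{equation}

\subsection{The double commutator}
We first count the electrons around $x_0$. For $s\ge4$ put $k_s=f*(|\cdot|^{-1}-s^{-1})_+$. By Newton's theorem, $\oP_\xi(x_0)$ exceeds the mean of $\oP_\xi$ on the sphere $\partial B_s(x_0)$ by
\[
\big(k_s*(\m-\rho_\xi)\big)(x_0).
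\]
This number is nonnegative by \eqref{eq:max}. We have $k_s\ge1/s$ on $B_{s/4}(0)$, and $0\le k_s(x)\le C(1+|x|)^{-1}\mathbf 1_{\{|x|\le s+1\}}$. With \eqref{eq:Lambda}, it follows that
\[
\frac1s\int_{B_{s/4}(x_0)}\rho_\xi\le(k_s*\m)(x_0)\le C\Lambda s^2 .
\]
In other words,
\begin{equation}\label{eq:count}
\int_{B_r(x_0)}\rho_\xi\le C\Lambda r^3\qquad\text{for all }r\ge1 .
\end{equation}

The weight $W$ is symmetric, smooth and bounded, with bounded derivatives. Since $\Psi$ is an eigenfunction,
\[
\langle W\Psi,(H-E_*-\cE)W\Psi\rangle=-\frac12\langle\Psi,[W,[W,H]]\Psi\rangle=h\sum_i\langle\Psi,|\nabla_iW|^2\Psi\rangle .
\]
We use \eqref{eq:w} and sum \eqref{eq:count} over dyadic shells. This gives
\begin{equation}\label{eq:delta}
\delta_\xi=\cE+\frac{h\lambda^2}4\int|\nabla v(x_0-x)|^2\rho_\xi(x)\,dx\le\cE+Ch\Lambda\lambda^2 .
\end{equation}
As $\cE\le\zm\Lambda$ and $1\le z_j\le\Lambda$, we deduce that
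\begin{equation}\label{eq:delta2}
\lambda\,\delta_\xi/z_j\le CA(\lambda),\qquad\lambda\,\delta_\xi^{1/2}\le\lambda(\Lambda+\delta_\xi/\Lambda)\le CA(\lambda).
\end{equation}

\subsection{The potential at the nucleus}
The function $D=\oP_\xi(x_0)-\oP_\xi$ is nonnegative by \eqref{eq:max}, and $D(x_0)=0$. By \eqref{eq:Lambda} and \eqref{eq:count},
\[
|\Delta D|=4\pi|f*(\m-\rho_\xi)|\le C\Lambda\qquad\text{on }B_2(x_0).
\]
Lemma \ref{lem:elem}(ii) gives $D(R_j)\le C\Lambda$. Together with \eqref{eq:PhiR} and \eqref{eq:move}, this yields
\begin{equation}\label{eq:top}
\oP_\xi(x_0)\le\oP_\xi(R_j)+C\Lambda\le C\Lambda+\delta_\xi/z_j+(w*\rho_\xi)(R_j).
\end{equation}

For the last term we use Lemma \ref{lem:elem}(iii), the bound \eqref{eq:count} with $r=2$, and Lemma \ref{lem:el}. Since $\Lambda^{1/6}h^{-1/2}=\alpha^{1/2}$, we find
\begin{equation}\label{eq:near}
(w*\rho_\xi)(R_j)\le C\Lambda^{1/6}\varrho_\xi^{5/6}\le C\Lambda^{1/6}+C\alpha^{1/2}\big(\delta_\xi^{1/2}+\Lambda+P_\xi\big).
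\end{equation}
Insert \eqref{eq:near} in \eqref{eq:top} and multiply by $\lambda$. Then \eqref{eq:max}, \eqref{eq:P} and \eqref{eq:delta2} give \eqref{eq:recursion}.

\subsection{Conclusion of Proposition \ref{prop}}
By \eqref{eq:apriori}, the number $\Sigma=\sup_{\lambda>0}\psi(\lambda)/A(\lambda)$ is finite. Since $A(2\lambda)\le8A(\lambda)$, the bound \eqref{eq:recursion} implies
\[
\Sigma\le C+8C\alpha^{1/2}\Sigma .
\]
Choose $\alpha_0\le1$ with $8C\alpha_0^{1/2}\le1/2$. Then $\Sigma\le2C$, which is \eqref{eq:exp}.

Next, take $\lambda=(h\Lambda)^{-1/3}$ in \eqref{eq:exp}. By Lemma \ref{lem:elem}(iv),
\[
P_\Psi\le C\big(\Lambda+(h\Lambda)^{1/3}\big).
\]
Also $\delta_\Psi=\cE\le\Lambda^2$. Lemma \ref{lem:el} applied to $\Psi$, with $h=\Lambda^{1/3}/\alpha$, gives
\[
\varrho_\Psi^{5/3}\le C\big(1+\Lambda^2h^{-1}+\Lambda^{2/3}h^{-1/3}\big)=C\big(1+\alpha\Lambda^{5/3}+\alpha^{1/3}\Lambda^{5/9}\big)\le C\big(1+\alpha^{1/3}\Lambda^{5/3}\big).
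\]
This is \eqref{eq:density}. \qed

\section{Proof of the main results}\label{sec:main}

\subsection{Proof of Theorem \ref{thm:core}}
We return to the original units. Let $N'\le N$ be the smallest electron number with $E_{N'}(\bR)=E_N(\bR)$. By the HVZ theorem, $H_{N'}(\bR)$ has a ground state $\Psi$. Since $E_{N'}\ge E_N$, its excess energy satisfies
\[
\cE:=E_{N'}(\bR)-E_{N'}\le E_N(\bR)-E_N .
\]
It is therefore enough to prove \eqref{eq:core} with $\cE$ in place of $E_N(\bR)-E_N$.

\medskip\noindent
{\em Choice of the length scale.} For $\ell>0$ define
\begin{equation}\label{eq:Lell}
\Lambda(\ell)=\max\Big\{\sup_x\m\big(\overline{B_\ell(x)}\big),\ \frac{\ell\cE}{\zm}\Big\}.
\end{equation}
This function is nondecreasing, and it satisfies $\Lambda(\ell)\ge Z$ and $\Lambda(2\ell)\le C\Lambda(\ell)$. Given $0<\eps\le\alpha_0$, let $\ell$ be the largest number in $2^{\mathbb Z}$ with $\Lambda(\ell)^{1/3}\ell\le\eps$. Put $\Lambda=\Lambda(\ell)$. Then
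\begin{equation}\label{eq:alpha}
c\eps\le\alpha=\Lambda^{1/3}\ell\le\eps .
\end{equation}

After rescaling by $\ell$, the assumption \eqref{eq:Lambda} holds and the excess energy is $\ell\cE\le\zm\Lambda$. So Proposition \ref{prop} applies. We combine \eqref{eq:density} with \eqref{eq:neighbours} and Lemma \ref{lem:elem}(iii). For every $j$ this gives
\begin{equation}\label{eq:key}
\sum_{k\ne j}z_k\,w\Big(\frac{R_j-R_k}\ell\Big)\le\frac{\ell\cE}{z_j}+C(1+\eps^{1/5}\Lambda).
\end{equation}

\medskip\noindent
{\em Bound on $\Lambda$.} We claim that there is a universal $\eps_0\in(0,\alpha_0]$ such that, for $\eps\le\eps_0$,
\begin{equation}\label{eq:Lbound}
\Lambda\le C\Big(Z+\frac{\ell\cE}{\zm}\Big).
\end{equation}
This is clear if the maximum in \eqref{eq:Lell} is the second entry. Otherwise, some ball of radius $\ell/4$ carries a nuclear charge of at least $c\Lambda$. Let $R_j$ be a nucleus in this ball. By \eqref{eq:w} and \eqref{eq:key},
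\[
c\Lambda-Z\le C\Big(\frac{\ell\cE}{\zm}+1+\eps^{1/5}\Lambda\Big).
\]
For small $\eps$ the last term can be absorbed, which proves \eqref{eq:Lbound}.

\medskip\noindent
{\em Conclusion.} Keep a single term on the left of \eqref{eq:key}, and use $w(x)\ge|x|^{-1}-v(0)$. With \eqref{eq:Lbound} we obtain
\begin{equation}\label{eq:pair}
\frac{z_k}{|R_j-R_k|}\le\frac\cE{z_j}+C\eps^{1/5}\frac\cE{\zm}+\frac{CZ}\ell .
\end{equation}
Fix $\eps\le\eps_0$ with $C\eps^{1/5}\le\eta/2$. By \eqref{eq:alpha} and \eqref{eq:Lbound}, $\ell^{-3}\le C_\eta(Z+\ell\cE/\zm)$. Hence
\[
\ell^{-1}\le C_\eta\big(Z^{1/3}+(\cE/\zm)^{1/4}\big).
\]
By Young's inequality, the last term in \eqref{eq:pair} is at most $\frac\eta2\,\cE/\zm+C_\eta Z^{4/3}$. Multiplying \eqref{eq:pair} by $z_j$ gives \eqref{eq:core}. \qed

\subsection{Proof of Theorem \ref{thm:main}}
For a minimizer, \eqref{eq:core} with $\eta=1/2$ reads $z_k/|R_j-R_k|\le CZ^{4/3}$. Exchanging $j$ and $k$ gives \eqref{eq:main}.

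In the preceding proof we now have $\cE=0$. Take $\eps=\eps_0$. Then \eqref{eq:alpha} and \eqref{eq:Lbound} give
\begin{equation}\label{eq:scales}
Z\le\Lambda\le CZ,\qquad cZ^{-1/3}\le\ell\le Z^{-1/3}.
\end{equation}
A ball of radius $r\ge\ell$ is covered by $C(r/\ell)^3$ balls of radius $\ell$. So it contains a nuclear charge of at most $C\Lambda(r/\ell)^3\le CZ^2r^3$. \qed

\subsection{Proof of Corollary \ref{cor}}
Take $N'$, $\Psi$, $\ell$ and $\Lambda$ as in the proof of Theorem \ref{thm:main}, and work in the rescaled units. Then $\delta_\Psi=0$, and $\varrho_\Psi\le C\Lambda$ by \eqref{eq:density}. In particular $|\Delta\oP_\Psi|\le C\Lambda$ on $\R^3$.

Put $\theta_j=\varphi_j(R_j)$ for the state $\Psi$, and $\theta=\min_j\theta_j$. By \eqref{eq:move} we have $\theta_j\le0$ and $\varphi_j\ge\theta_j$ everywhere. So \eqref{eq:ident} and \eqref{eq:PhiR} give, for every $j$,
\[
\oP_\Psi\ge\theta_j\quad\text{on }\R^3,\qquad\qquad\oP_\Psi(R_j)\le\theta_j+C\Lambda .
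\]
Evaluating the first bound at the nucleus where $\theta$ is attained shows that $\theta_j\le\theta+C\Lambda$ for all $j$. Lemma \ref{lem:elem}(ii), applied to $\oP_\Psi-\theta_j$ around each $R_j$, now yields
\[
\oP_\Psi\le\theta+C\Lambda\qquad\text{on }K=\bigcup_j\overline{B_1(R_j)} .
\]

Let $\mu$ be the equilibrium measure of $K$, with total mass $\operatorname{cap}(K)$. Its potential $U=\mu*|\cdot|^{-1}$ satisfies $U\le1$ everywhere and $U=1$ in the interior of $K$. Therefore
\begin{equation}\label{eq:cap}
\Zt-N'\le\int U\,f*(\m-\rho_\Psi)=\int\oP_\Psi\,d\mu\le(\theta+C\Lambda)\operatorname{cap}(K).
\end{equation}
We have $\theta\le0$ and $N'\le N$. In the original units, $\operatorname{cap}(K)$ equals $\ell^{-1}\operatorname{cap}\big(\bigcup_j\overline{B_\ell(R_j)}\big)$. So \eqref{eq:cap} and \eqref{eq:scales} give \eqref{eq:charge}.

If $N\le\Zt$, the left side of \eqref{eq:cap} is nonnegative, and hence $\theta_j\ge\theta\ge-C\Lambda$. Use $\Psi$ as a trial state for the molecule without the $j$-th nucleus. In the original units,
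\[
E_N(\bR\setminus R_j)\le E_{N'}(\bR\setminus R_j)\le E_N(\bR)-\frac{z_j\theta_j}\ell\le E_N(\bR)+Cz_jZ^{4/3}.
\]
The lower bound in \eqref{eq:binding} follows by sending the $j$-th nucleus to infinity in any trial state for $H_N(\bR\setminus R_j)$. \qed

\begin{thebibliography}{99}

\bibitem{Agmon} S. Agmon. {\em Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations}. Princeton University Press, 1982.

\bibitem{Blanc} X. Blanc. Lower bound for the interatomic distance in Lennard-Jones clusters. {\em Comput. Optim. Appl.} 29 (2004), pp. 5--12.

\bibitem{BL12} X. Blanc and M. Lewin. Existence of the thermodynamic limit for disordered quantum Coulomb systems. {\em J. Math. Phys.} 53 (2012), 095209.

\bibitem{BL15} X. Blanc and M. Lewin. The crystallization conjecture: a review. {\em EMS Surv. Math. Sci.} 2 (2015), pp. 255--306.

\bibitem{CFKS} H. L. Cycon, R. G. Froese, W. Kirsch and B. Simon. {\em Schr\"odinger Operators}. Springer, 1987.

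\bibitem{DL} F. J. Dyson and A. Lenard. Stability of matter I, II. {\em J. Math. Phys.} 8 (1967), pp. 423--434, and 9 (1968), pp. 698--711.

\bibitem{Fef} C. Fefferman. The thermodynamic limit for a crystal. {\em Commun. Math. Phys.} 98 (1985), pp. 289--311.

\bibitem{HLS} C. Hainzl, M. Lewin and J. P. Solovej. The thermodynamic limit of quantum Coulomb systems. Part II. Applications. {\em Adv. Math.} 221 (2009), pp. 488--546.

\bibitem{Ivrii} V. Ivrii. Asymptotics of the ground state energy of heavy molecules and related topics. Preprint, 2012.

\bibitem{Lew11} M. Lewin. Geometric methods for nonlinear many-body quantum systems. {\em J. Funct. Anal.} 260 (2011), pp. 3535--3595.

\bibitem{Lew25} M. Lewin. Some open mathematical problems concerning charged quantum particles. {\em C. R. Physique} 26 (2025), pp. 369--380.

\bibitem{Lieb76} E. H. Lieb. The stability of matter. {\em Rev. Mod. Phys.} 48 (1976), pp. 553--569.

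\bibitem{Lieb79} E. H. Lieb. The $N^{5/3}$ law for bosons. {\em Phys. Lett. A} 70 (1979), pp. 71--73.

\bibitem{LS} E. H. Lieb and R. Seiringer. {\em The Stability of Matter in Quantum Mechanics}. Cambridge University Press, 2010.

\bibitem{LT75} E. H. Lieb and W. E. Thirring. Bound for the kinetic energy of fermions which proves the stability of matter. {\em Phys. Rev. Lett.} 35 (1975), pp. 687--689.

\bibitem{LT86} E. H. Lieb and W. E. Thirring. Universal nature of van der Waals forces for Coulomb systems. {\em Phys. Rev. A} 34 (1986), pp. 40--46.

\bibitem{LY} E. H. Lieb and H.-T. Yau. The stability and instability of relativistic matter. {\em Commun. Math. Phys.} 118 (1988), pp. 177--213.

\bibitem{NR} P. T. Nam and S. Rademacher. Exponential bounds of the condensation for dilute Bose gases. arXiv preprint, July 2023.

\bibitem{OAI} OpenAI. Uniform excess charge for Coulomb molecules and the outer radius of neutral atoms. Preprint, September 2026, github.com/openai/math.

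\bibitem{RS} M. B. Ruskai and J. P. Solovej. Asymptotic neutrality of polyatomic molecules. In {\em Schr\"odinger Operators}, Lecture Notes in Physics 403, Springer, 1992, pp. 153--174.

\bibitem{Simon} B. Simon. Schr\"odinger operators in the twenty-first century. In {\em Mathematical Physics 2000}, Imperial College Press, 2000, pp. 283--288.

\bibitem{Sol90} J. P. Solovej. Asymptotic neutrality of diatomic molecules. {\em Commun. Math. Phys.} 130 (1990), pp. 185--204.

\bibitem{Tho24} E. Thoma. Overcrowding and separation estimates for the Coulomb gas. arXiv:2210.05902.

\bibitem{Tho25} E. Thoma. A maximum principle for the Coulomb gas: microscopic density bounds, confinement estimates, and high temperature limits. Preprint, 2025.

\end{thebibliography}
\end{document}
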